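\documentclass[]{article}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Existence of Stable Magnetic Monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Topology shows that grand unified theories contain magnetically charged field configurations, but not that any of them is a stable particle. I prove that stable monopoles exist in the classical theory for any compact semisimple gauge group, any Higgs representation and any potential that makes the physical scalars massive. They are smooth absolute minima of the energy, they are strictly bound against fission, and their charges generate all topological charges. A group-theoretic test identifies charges that are stable for every such potential, and when the charge is an integer, the smallest one always passes it.
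\end{abstract}

\section{History of the Existence Problem}

Does every grand unified theory (GUT) contain a stable magnetic monopole, and if it does, what is its charge? In 1931 Dirac determined the charges that quantum mechanics permits~\cite{Dirac}, and in 1974 't~Hooft and Polyakov found a monopole in a spontaneously broken gauge theory~\cite{tHooft,Polyakov}. The general argument, reviewed by Preskill~\cite{Preskill} and Rajantie~\cite{Rajantie}, is topological. If a semisimple group is broken to a subgroup with a U(1) factor, the Higgs field can wind around the set of vacua in a way that no continuous deformation can undo.

However, this only shows that there are charged \emph{configurations}. A stable particle requires the energy to reach its minimum among them, and that may never happen, because the configuration can break into pieces that move off to infinity. This is what is expected already for charge two in the SU(2) theory, and Sutcliffe has recently simulated such fission~\cite{Sutcliffe}. Even the smallest charge is not obviously safe. In theories with several stages of symmetry breaking it can be much heavier than a multiply charged monopole~\cite{LMS}, so one has to exclude processes such as $1\to 3+(-2)$.

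When the Higgs field is in the adjoint representation and the potential vanishes, absolute minima can be found from first-order equations~\cite{Bogomolny,PS,JT}. Much less is known with a potential. In 1976 Tyupkin, Fateev and Shvarts minimised the SU(2) energy within a spherically symmetric ansatz~\cite{TFS}, and symmetric solutions were later studied for larger groups~\cite{DT,SW}. In 1998 Androulakis and Dostoglou proved linear stability of the SU(2) solution for small Higgs coupling~\cite{AD}. Without symmetry, SU(2) solutions have been obtained by min-max methods. Those of Sibner and Talvacchia~\cite{ST} have zero charge, and the charge of those of Cheng, Fadel and Lara~\cite{CFL} is not determined. I am not aware of an earlier proof that the unrestricted minimum is attained in a charged sector with a non-zero potential, even for SU(2).

Meanwhile, the long-range field was classified by Goddard, Nuyts and Olive~\cite{GNO}, who took an inverse-square law as their starting point. Brandt and Neri~\cite{BN} and Coleman~\cite{Coleman} found which of these fields are stable (see also Ref.~\cite{HOR}), and Coleman pointed out that non-Abelian charges can turn so as to attract each other.

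The purpose of this paper is to prove that stable monopoles exist, with no symmetry ansatz and no small parameter, and to determine their long-range field. The compactness argument follows the ideas of Lions~\cite{Lions} and of Sacks and Uhlenbeck~\cite{SU}. The plan of excluding fission by long-range attraction comes from the work of Esteban~\cite{Esteban} and of Manton, Schroers and Singer~\cite{MSS,Schroers} on Skyrmions. For monopoles, as we will see, it can be carried through in general.

\section{Monopole Solutions}

\subsection{Monopoles in Grand Unified Theories}

Let the gauge group $G$ be compact, connected and semisimple. By passing to its covering group, we can take it to be simply connected. The Higgs field $\Phi$ takes values in an orthogonal representation of $G$, which may be reducible. The static energy is
\begin{equation}
E(A,\Phi)=\int_{\R^3}\left(\tfrac12|B|^2+\tfrac12|D\Phi|^2+V(\Phi)\right)d^3x,
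\end{equation}
where $D=d+A$, $F$ is the field strength and $B_i=\frac12\epsilon_{ijk}F_{jk}$. The gauge couplings are absorbed in an invariant inner product $\langle\,,\rangle$ on the Lie algebra. The potential $V\ge0$ is smooth and $G$-invariant, has a non-empty zero set $Z$, and satisfies two conditions:
\begin{enumerate}
\item[(V1)] For some $\rho$, we have $\Phi\cdot\nabla V(\Phi)>0$ whenever $|\Phi|\ge\rho$.
\item[(V2)] At each point of $Z$, the kernel of the Hessian $V''$ is the tangent space of the gauge orbit.
\end{enumerate}
The first holds for any quartic potential with a positive definite quartic part. The second says that the physical scalars are massive. Together they imply that $Z$ is a finite union of orbits inside $|\Phi|<\rho$, and that
\begin{equation}
\dist(\Phi,Z)^2\le C\,V(\Phi)\qquad\text{for }|\Phi|\le\rho. \label{coercive}
\end{equation}
Throughout, $C$ and $\kappa$ denote positive constants whose values may change.

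Choose one of the orbits, $M=G\Phi_0\cong G/H$, as the \emph{vacuum manifold}. Fix $\delta$ so small that the closed $\delta$-neighbourhoods of the orbits are disjoint, lie in $|\Phi|<\rho$, and have a smooth nearest-point projection $\Pi$ onto the orbit. If a smooth finite-energy configuration has $\dist(\Phi,M)\to0$ at infinity, then $\Pi\Phi$ maps large spheres to $M$. We say that it has \emph{charge} $q\in\pi_2(M)$ if this map is freely homotopic to a representative of $q$. When $H$ is disconnected, $q$ is fixed only up to the action of the finite group $\pi_1(M)$, and we allow each of these values.

Let $m(q)$ be the infimum of the energy at charge $q$. It is finite. Indeed, because $G$ acts transitively on $M$, any smooth map from the sphere to $M$ is covariantly constant for some gauge field. Extending both radially gives $|B|=O(r^{-2})$, and they can be cut off near the origin. Clearly $m(0)=0$.

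\subsection{Magnetic Weights}

Let $H_0$ be the identity component of $H$ and $\mathfrak t$ the Lie algebra of a maximal torus in it. A \emph{magnetic weight} is an element $Q\in\mathfrak t$ with $\exp(2\pi Q)=1$. It defines a \emph{Dirac field},
\begin{equation}
\Phi=\Phi_0,\qquad A_Q=\frac Q2(1-\cos\theta)\,d\varphi,\qquad B_Q=Q\,\frac{x}{2r^3}, \label{dirac}
\end{equation}
with the usual second gauge patch around $\theta=\pi$. The charges $\pi_2(M)\cong\pi_1(H_0)$ are the cosets of the coroot lattice of $H_0$ in the lattice of magnetic weights, and the field (\ref{dirac}) has charge $q$ when $Q\in q$.

We normalise the roots $\alpha$ of $H_0$ so that $\operatorname{ad}Q$ has eigenvalues $i\alpha(Q)$, with $\alpha(Q)\in\Z$. In each coset, the weights with
\begin{equation}
|\alpha(Q)|\le1\quad\text{for all roots }\alpha \label{minuscule}
\end{equation}
form a single orbit of the Weyl group~\cite{Coleman,HOR}. They are exactly the \emph{shortest} weights in the coset, because subtracting a coroot $\alpha^\vee$ gives
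\begin{equation}
|Q-\alpha^\vee|^2=|Q|^2-(\alpha(Q)-1)|\alpha^\vee|^2. \label{shorten}
\end{equation}
We write $N(q)$ for their squared length. We say that two charges \emph{attract} if they have shortest weights $Q,Q'$ with $\langle Q,Q'\rangle<0$.

\subsection{Stable Charges}

A \emph{splitting} of a charge $q\ne0$ is a decomposition $q=q_1+\dots+q_k$ with $k\ge2$ and all $q_j\neq0$. We call $q$
\begin{align}
\text{\emph{stable}}&\quad\text{if }\ m(q)<\textstyle\sum_j m(q_j)\ \text{ for every splitting},\\
\text{\emph{irreducible}}&\quad\text{if }\ N(q)<\textstyle\sum_j N(q_j)\ \text{ for every splitting}.
\end{align}
The first property concerns the full non-linear field theory. The second is a property of a lattice, and does not involve the Higgs masses or self-couplings. The main result connects them.

\medskip
\noindent\textbf{Theorem.} \emph{Assume} (V1) \emph{and} (V2).
\begin{enumerate}
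\item[(a)] \emph{For every stable charge $q$ there is a smooth static solution with charge $q$ and energy $m(q)$.}
\item[(b)] \emph{For any minimiser of charge $q$, both $|D\Phi|$ and $\dist(\Phi,M)$ decay exponentially. As $R\to\infty$, the rescaled field $R^2B(Rx)$ converges in $L^2(|x|>1)$, up to gauge transformations, to $B_Q$, where $Q$ is a shortest weight in $q$.}
\item[(c)] \emph{Every charge $q\neq 0$ is a sum of stable charges $q_j$, no two of which attract, with $m(q)=\sum_jm(q_j)$.}
\item[(d)] \emph{Every irreducible charge is stable. The irreducible charges generate $\pi_2(M)$, and if $\pi_2(M)\cong\Z$ they include $\pm1$.}
\end{enumerate}

The rest of the paper proves these statements in order. The analysis relies on two theorems of Uhlenbeck~\cite{Uhlenbeck,Wehrheim}, valid for any compact gauge group. In them, $H^k$ is the Sobolev space with $k$ square-integrable derivatives.
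\begin{enumerate}
\item[(U1)] On a ball where $\|F\|_{L^{3/2}}$ is below a fixed constant, an $H^1$ gauge field can be brought by an $H^2$ gauge transformation to Coulomb gauge, $\partial_iA_i=0$, with $\|A\|_{H^1}\le C\|F\|_{L^2}$.
\item[(U2)] On $\R^3$, or outside a ball, a sequence of $H^1_{\rm loc}$ gauge fields on a fixed bundle with bounded $\|F\|_{L^2}$ has a subsequence that converges weakly in $H^1$ on compact sets after $H^2_{\rm loc}$ gauge transformations.
\end{enumerate}

\section{Monopoles as Energy Minima}

\subsection{The Charge of a Rough Configuration}

A limit of configurations with bounded energy need not be continuous, so we first need a more robust definition of the charge. For the adjoint SU(2) theory one was given by Groisser~\cite{Groisser}. Here I use a gauge-covariant version of the averaging familiar from degree theory~\cite{BrN}.

Replacing $\Phi$ by $\rho\Phi/|\Phi|$ wherever $|\Phi|>\rho$ increases neither $|D\Phi|$ nor $V$. We can therefore assume $|\Phi|\le\rho$. For smooth fields and $0<s\le1$, define
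\begin{equation}
\bar\Phi_s(x)=\avg_{y\in\ball_s(x)}P(x,y)\Phi(y),\qquad\bar\Phi=\bar\Phi_1,
\end{equation}
where $\ball_s(x)$ is the ball of radius $s$ and $P(x,y)$ is parallel transport along the straight line from $y$ to $x$.

Take $x=0$ and use the radial gauge, in which $P=1$ and $A_j(y)=\int_0^1t\,y_iF_{ij}(ty)\,dt$. Minkowski's inequality gives
\begin{equation}
\|A\|_{L^2(\ball_s)}\le s\int_0^1t^{-1/2}dt\;\|B\|_{L^2(\ball_s)}=2s\|B\|_{L^2(\ball_s)}.
\end{equation}
Since $\nabla\Phi=D\Phi-A\Phi$, it follows that $\|\nabla\Phi\|^2_{L^2(\ball_s)}\le CE(\ball_s)$, where $E(\ball_s)$ is the energy in the ball. By Poincar\'e's inequality, for either $S=Z$ or $S=M$,
\begin{equation}
\dist(\bar\Phi_s(x),S)^2\le2\avg_{\ball_s(x)}\dist(\Phi,S)^2+\frac Cs\,E(\ball_s(x)). \label{poincare}
\end{equation}
Combining this with Eq.~(\ref{coercive}), we find a constant $\varepsilon_0>0$ such that
\begin{equation}
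E(\ball_1(x))<\varepsilon_0\quad\Longrightarrow\quad\dist(\bar\Phi(x),Z)\le\delta. \label{small}
\end{equation}

The averaged field also depends continuously on the configuration. Two parallel transports differ by at most $C\int_0^1|A-A'|(x+t(y-x))\,dt$. The average of the integrand over $y\in\ball_1(x)$ is at most $Ct^{-3/4}\|A-A'\|_{L^4(\ball_1(x))}$, which is integrable in $t$. Therefore
\begin{equation}
|\bar\Phi(x)-\bar\Phi'(x)|\le C\left(\|A-A'\|_{L^4(\ball_1(x))}+\|\Phi-\Phi'\|_{L^4(\ball_1(x))}\right). \label{cont}
\end{equation}
By smooth approximation, $\bar\Phi$ is thus a well-defined continuous function for all $H^1_{\rm loc}$ fields with $|\Phi|\le\rho$. It obeys Eqs.~(\ref{small}) and (\ref{cont}), and it is covariant under $H^2_{\rm loc}$ gauge transformations.

From now on, a \emph{configuration} is a finite-energy pair $u=(A,\Phi)$ of this kind with $\dist(\bar\Phi,M)\le\delta$ outside some ball. Its charge is that of $\Pi\bar\Phi$ on large spheres. This is gauge invariant, because a continuous map from $\R^3$ to $G$ is homotopic to the identity element.

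We have to check that the two definitions agree when the fields are smooth at large $r$ and $\dist(\Phi,M)\to0$. Fix a small $\eta>0$, and consider the points $x$ at which $E(\ball_s(x))>\eta s$ for some $s\le1$. By Vitali's covering lemma they are covered by balls $\ball_{5s_i}(x_i)$ with $\sum s_i\le E/\eta$. Hence there are arbitrarily large spheres around the origin that avoid them. On such a sphere, Eq.~(\ref{poincare}) shows that $\dist(\bar\Phi_s,M)\le\delta$ for all $s\le1$, so $\Pi\bar\Phi_s$ is a homotopy from $\Pi\Phi$ to $\Pi\bar\Phi$.

Let $m(q)$ now denote the infimum over this larger class. We will see in Section~\ref{sec:int} that it is approached by smooth fields of the original kind, so its value has not changed. If the total energy is below $\varepsilon_0$, then $\Pi\bar\Phi$ is defined on all of $\R^3$ and the charge vanishes. This gives a gap,
\begin{equation}
m(q)\ge\varepsilon_0\qquad\text{for }q\ne0. \label{gap}
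\end{equation}

\subsection{Fission}

The next step is to show that charge cannot escape from a sequence of configurations without taking the corresponding energy with it.

\medskip
\noindent\textbf{Lemma 1.} \emph{Let $u_n$ have charges $q_n$ and bounded energy. After passing to a subsequence, there are configurations $u^1,\dots,u^k$, with $k\ge0$, such that $\sum_jE(u^j)\le\liminf E(u_n)$ and $q_n=\sum_jq_n^j$, where $q^j_n$ is a charge of $u^j$.}

\medskip
\noindent\emph{Proof.} Let $X_n$ be the set of points where $E(u_n;\ball_1(x))\ge\varepsilon_0$. A maximal subset with mutual distances at least $2$ has at most $E(u_n)/\varepsilon_0$ points, and the balls of radius $2$ around them cover $X_n$. Pass to a subsequence on which the number of points is constant and each mutual distance either stays bounded or tends to infinity. Grouping the points that stay close, we obtain centres $y_n^1,\dots,y_n^k$ that move apart, and a fixed $R_0$ such that the open balls $\ball_{R_0}(y_n^j)$ cover $X_n$.

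For large $n$ the complement of these balls is connected. By Eq.~(\ref{small}), $\bar\Phi_n$ is within $\delta$ of a single orbit there, and this orbit must be $M$. The charge on a large sphere is therefore a sum $q_n=\sum_jq_n^j$ of charges on the boundaries of the balls.

Now translate $y_n^j$ to the origin and apply (U2). The Higgs fields are bounded in $H^1_{\rm loc}$, because $|\Phi_n|\le\rho$ and $D\Phi_n$ is bounded in $L^2$. A subsequence thus converges to a limit $u^j$, weakly in $H^1_{\rm loc}$ and strongly in $L^4_{\rm loc}$. It follows that $B_n$ and $D\Phi_n$ converge weakly in $L^2_{\rm loc}$ and $V(\Phi_n)$ converges in $L^1_{\rm loc}$. The balls $\ball_R(y_n^j)$ are eventually disjoint for every fixed $R$, so lower semicontinuity gives the energy inequality.

Finally, Eq.~(\ref{cont}) shows that $\bar\Phi_n\to\bar\Phi^j$ uniformly on compact sets. Hence $\dist(\bar\Phi^j,M)\le\delta$ for $|x|\ge R_0$, and for large $n$ the maps $\Pi\bar\Phi_n$ and $\Pi\bar\Phi^j$ are homotopic on the sphere $|x|=R_0$. \hfill$\square$

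\medskip
Each $u^j$ has only finitely many values of the charge, so no sequence of distinct charges can have bounded energy. In other words,
\begin{equation}
\{q:m(q)\le\Lambda\}\ \text{ is finite for every }\Lambda. \label{finite}
\end{equation}

Suppose now that $q$ is stable, and apply the lemma to a minimising sequence. We obtain $q=\sum_jq_j$ with $\sum_jm(q_j)\le\sum_jE(u^j)\le m(q)$. By stability, only one $q_j$ can be non-zero. The corresponding $u^j$ has charge $q$ and energy $m(q)$.

\subsection{Smoothness}
\label{sec:smooth}

A compactly supported variation, followed by the truncation to $|\Phi|\le\rho$, does not change the charge. A minimiser is therefore a weak solution of the field equations
\begin{equation}
D_jF_{ji}=L_\Phi^TD_i\Phi,\qquad D_jD_j\Phi=\nabla V(\Phi), \label{eom}
\end{equation}
where $L_\Phi$ is the linear map $\xi\mapsto\xi\Phi$ from the Lie algebra to the space of Higgs fields.

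On a small ball we can use (U1), and the equations become elliptic, with
\begin{equation}
|\Delta A|+|\Delta\Phi|\le C\left(1+|A|^3+(1+|A|)(|\nabla A|+|\nabla\Phi|)\right).
\end{equation}
The right-hand side is in $L^{3/2}$, so interior estimates and the Sobolev embedding put the gradients in $L^3$. The right-hand side is then in $L^p$ for all $p<3$, which puts the gradients in every $L^p$ with $p<\infty$. Schauder estimates now give smoothness. The transition functions between these local gauges satisfy $dg=gA-A'g$, so they are smooth too. Because every bundle over $\R^3$ is trivial, the minimiser is gauge equivalent to a smooth solution.

Far from the origin, the same argument applies on unit balls, and it bounds every derivative uniformly. Since the energy in these balls tends to zero, $|B|$, $|D\Phi|$ and $\dist(\Phi,Z)$ tend to zero uniformly. So does $|\Phi-\bar\Phi|$, and hence $\dist(\Phi,M)\to0$. This proves part (a).

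\section{Monopoles at Long Distances}

To compare a monopole with its possible decay products, we need to know its field far from the core. In this section $u=(A,\Phi)$ is any smooth minimiser of charge $q$. The first two steps adapt estimates that are known for SU(2)~\cite{JT,CFL}.

\subsection{The Massive Fields}

Write $\psi_i=D_i\Phi$. Commuting derivatives and using Eq.~(\ref{eom}), we find
\begin{equation}
D_jD_j\psi_i=\left(V''(\Phi)+L_\Phi L_\Phi^T\right)\psi_i+2F_{ji}\psi_j.
\end{equation}
On $M$, both matrices in the bracket are non-negative. The kernel of the first is the tangent space of $M$, by (V2), and the kernel of the second is the normal space. Their sum is therefore positive definite. Because $F\to0$, we have $\Delta|\psi|^2\ge\kappa^2|\psi|^2$ at large $r$, and the maximum principle gives $|\psi|^2\le Ce^{-\kappa r}$.

Interpolation with the uniform bounds of Section~\ref{sec:smooth} shows that every covariant derivative of $\psi$ decays exponentially too. The same is true of $\dist(\Phi,M)\le C|\nabla V(\Phi)|=C|D_i\psi_i|$.

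We can now remove the massive fields. At large $r$, put $\Phi'=\Pi\Phi$. By equivariance $D_i\Phi'=d\Pi(\psi_i)$ is tangent to $M$, so there is a unique $w_i$ orthogonal to $\ker L_{\Phi'}$ with $w_i\Phi'=D_i\Phi'$. The field $A'=A-w$ leaves $\Phi'$ covariantly constant. It is therefore a gauge field on the $H$-bundle $\{(x,g):g\Phi_0=\Phi'(x)\}$, and we restrict it to a connected component that is an $H_0$-bundle of class $q$. The differences $w$ and $\Phi-\Phi'$ decay exponentially with their covariant derivatives. Hence $A'$ satisfies the source-free Yang--Mills equation up to an exponentially small error.

\subsection{The Coulomb Field}

The stress tensor of a solution is conserved, and up to exponentially small terms it is $T_{ij}=\frac12\delta_{ij}|B|^2-\langle B_i,B_j\rangle$. Integrate $\partial_i(x_jT_{ij})=T_{ii}$ over $R<r<R'$. Because the energy is finite, the outer boundary term tends to zero along some sequence $R'\to\infty$. In terms of the radial and tangential parts $B_r$ and $B_T$, the result is
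\begin{equation}
I(R)\equiv\int_{r>R}|B|^2=R\oint_{r=R}\left(|B_r|^2-|B_T|^2\right)+O(e^{-\kappa R}).
\end{equation}
It follows that
\begin{equation}
\frac{d}{dR}\big(RI(R)\big)=-2R\oint_{r=R}|B_T|^2+O(e^{-\kappa R}).
\end{equation}
Since $RI(R)\geq0$, we conclude that
\begin{equation}
RI(R)\to\ell<\infty,\qquad\int_{r>1}r|B_T|^2<\infty. \label{virial}
\end{equation}

Take any sequence $R_n\to\infty$, and let $A_n$ be the pull-back of $A'$ under $x\mapsto R_nx$, on the region $r>\frac12$. By Eq.~(\ref{virial}), its magnetic field satisfies
\begin{equation}
\int_{r>s}|B_n|^2\to\frac\ell s,\qquad\int_{r>s}|B_{n,T}|^2\to0\qquad(s\ge\tfrac12). \label{blowdown}
\end{equation}
By (U2), a subsequence converges after gauge transformations, weakly in $H^1_{\rm loc}$ and strongly in $L^4_{\rm loc}$. This is enough to pass to the limit in the weak Yang--Mills equation. The limit is thus a Yang--Mills field with $B_T=0$, and it is smooth in a suitable gauge by the argument of Section~\ref{sec:smooth}.

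In the gauge $A_r=0$, the condition $B_T=0$ says that the limit is independent of $r$, so it is a Yang--Mills field on the two-sphere. Every such field is gauge equivalent to some $A_Q$~\cite{GNO,AB}. The bundle has not changed, so $Q\in q$. We may therefore assume that $c_n=A_n-A_Q\to0$ in $L^4_{\rm loc}$, and by approximation we may take the gauge transformations to be smooth. Lower semicontinuity and Eq.~(\ref{blowdown}) give
\begin{equation}
\pi|Q|^2\le\ell. \label{lsc}
\end{equation}

Next, we replace the tail of the monopole by an exact Dirac field. First interpolate from $(A,\Phi)$ to $(A',\Phi')$ between the radii $R_n/4$ and $R_n/2$, which changes the energy by $O(e^{-\kappa R_n})$. Then, in the rescaled variable, replace $A_n$ by $A_Q+\chi c_n$. Here $\chi(r)$ is smooth and non-increasing, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. The Higgs field stays covariantly constant, and the new field strength is
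\begin{equation}
\chi F_n+(1-\chi)F_Q+d\chi\wedge c_n-\chi(1-\chi)\,c_n\wedge c_n.
\end{equation}
The last two terms tend to zero in $L^2$. Applying convexity to the first two, and then Eq.~(\ref{blowdown}), we find that the resulting configuration $\tilde u_n$ obeys
\begin{align}
R_n\big(E(\tilde u_n)-m(q)\big)&\le\frac12\int(1-\chi)\left(|B_Q|^2-|B_n|^2\right)+o(1)\nonumber\\
&=\frac{\pi|Q|^2-\ell}{2}\int_1^\infty\frac{1-\chi}{r^2}\,dr+o(1).
\end{align}
The left-hand side is non-negative, because $\tilde u_n$ has charge $q$. Together with Eq.~(\ref{lsc}), this forces $\ell=\pi|Q|^2$. Thus the norms of $B_n$ on $r>1$ converge to that of $B_Q$, and the weak convergence is in fact strong. We have also proved the following.

\medskip
\noindent\textbf{Lemma 2.} \emph{Along a subsequence of any $R_n\to\infty$, there are smooth configurations $\tilde u_n$ of charge $q$ that equal a fixed Dirac field $A_Q$ for $r\ge2R_n$, up to gauge, and have}
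\begin{equation}
E(\tilde u_n)=m(q)+o(1/R_n). \label{trunc}
\end{equation}

\subsection{The Choice of Weight}

It remains to show that $Q$ is a shortest weight. If it is not, then $p=\alpha(Q)\ge2$ for some root, and the Dirac field has the instability found by Brandt and Neri~\cite{BN}. We need it in a compactly supported form.

Identify the real two-plane belonging to the root $\alpha$ with $\mathbb C$, so that $\operatorname{ad}Q$ acts as $ip$. Consider the perturbation $b=f(r)\beta$ with values in this plane, where $f$ is real and
\begin{equation}
\beta=e^{-i\varphi}\cos^{p-2}(\theta/2)\,(d\theta-i\sin\theta\,d\varphi).
\end{equation}
This form is smooth at $\theta=0$. In the second gauge patch it is multiplied by $e^{ip\varphi}$, and it is smooth at $\theta=\pi$ because $p\ge2$. It is covariantly closed, because $\sigma=\cos^{p-2}(\theta/2)$ satisfies $(\sigma\sin\theta)'=(1-p\sin^2(\theta/2))\sigma$.

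In an orthonormal frame we have $b_\varphi=-ib_\theta$, and hence $\langle F_{\theta\varphi},[b_\theta,b_\varphi]\rangle=-p|b|^2/4r^2$. The energy of $A_Q+tb$ therefore differs from that of $A_Q$ by
\begin{equation}
\frac{t^2}2\oint_{S^2}|\beta|^2\int\left(f'^2-\frac{p}{2r^2}f^2\right)dr+O(t^3).
\end{equation}
The constant $1/4$ in Hardy's inequality is sharp, and $p/2>1/4$. Hence the radial integral is negative for some smooth $f$ with compact support, which by scaling we can place in $r>2$. For a small fixed $t$, the perturbation lowers the energy by some $\Delta E>0$.

Now scale this perturbation up by $R_n$ and apply it to $\tilde u_n$. It lies in the Lie algebra of $H$, so the Higgs terms remain zero, and the energy drops by $\Delta E/R_n$. By Eq.~(\ref{trunc}) it ends up below $m(q)$, which is impossible.

Thus $Q$ satisfies Eq.~(\ref{minuscule}). All shortest weights in $q$ are conjugate, so the limit is independent of the sequence up to gauge, and Lemma~2 holds with any one of them. This proves part (b).

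\section{Monopole Interactions}
\label{sec:int}

\subsection{Well-Separated Monopoles}

Suppose that the charges $q_1,\dots,q_k$ have minimisers, and choose any shortest weights $Q_j\in q_j$. By taking successive subsequences, we can use Lemma~2 with the same radii $R=R_n$ for all of them. Fix distinct points $z_j$ and a small $\epsilon>0$, and put the monopoles at $x_j=dz_j$, where $d=R/\epsilon$.

Let $a_j$ be the Abelian Dirac potential centred at $x_j$, with magnetic field
\begin{equation}
h_j=\frac{x-x_j}{2|x-x_j|^3}.
\end{equation}
Near another centre $x_i$, write $a_j$ in the radial gauge about $x_i$, so that it is $O(R/d^2)$ in $\ball_{4R}(x_i)$. Multiply it by a cut-off that vanishes in $\ball_{3R}(x_i)$ and equals one near the boundary of $\ball_{4R}(x_i)$. The modified potential $\tilde a_j$ still has a magnetic field of size $O(d^{-2})$ in that ball.

Outside the balls $\ball_{2R}(x_i)$, take $\Phi=\Phi_0$ and $A=\sum_jQ_j\tilde a_j$. In the shell $2R<|x-x_i|<3R$ this is exactly the Dirac field of weight $Q_i$, so we can attach the core of the $i$th truncated monopole. This gives smooth fields on a $G$-bundle over $\R^3$, which is necessarily trivial. The bundle at infinity has weight $\sum_jQ_j$, so the charge is $\sum_jq_j$.

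Outside the cores the energy is quadratic in the Abelian fields. Its diagonal terms complete the energies of the truncated monopoles, with an error $O(R^3/d^4)$. Its cross terms can be replaced by integrals of $h_i\cdot h_j$ over all space with an error $O(R/d^2)$, because $\int_{\ball_{4R}(x_i)}|h_i|=O(R)$. Using $\int h_i\cdot h_j=\pi/|x_i-x_j|$ and Eq.~(\ref{trunc}), we obtain
\begin{equation}
E=\sum_jm(q_j)+\frac1d\left(\pi\sum_{i<j}\frac{\langle Q_i,Q_j\rangle}{|z_i-z_j|}+O(\epsilon)+\frac{o(1)}\epsilon\right). \label{coulomb}
\end{equation}
The constant in $O(\epsilon)$ is independent of $n$, and $o(1)\to0$ as $n\to\infty$. Choosing first $\epsilon$ small and then $n$ large, we can make both errors as small as we like. Therefore, for charges that have minimisers,
\begin{align}
m(q_1+\dots+q_k)&\le m(q_1)+\dots+m(q_k), \label{subadd}\\
m(q_1+q_2)&<m(q_1)+m(q_2)\qquad\text{if $q_1$ and $q_2$ attract}. \label{bind}
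\end{align}

\subsection{The Lightest Decay Products}

Let $q\neq0$, and consider all ways of writing it as a sum of $k\ge1$ non-zero charges with $\sum_jm(q_j)\le m(q)$. By Eqs.~(\ref{gap}) and (\ref{finite}), there are only finitely many. Choose one with the smallest value of $\sum_jm(q_j)$, and among those, one with the largest $k$.

Every $q_j$ is then stable, since otherwise we could split it further. By part (a) it has a minimiser, so Eq.~(\ref{subadd}) gives $m(q)=\sum_jm(q_j)$. If two of the charges attracted, we could replace them by their sum, omitting it if it is zero, and Eq.~(\ref{bind}) would lower the total. This proves part (c). The glued fields are smooth and lie in $M$ outside a compact set, so Eq.~(\ref{coulomb}) also confirms that enlarging the class of configurations did not change $m(q)$.

For the same decomposition, choose shortest weights $Q_j\in q_j$ that make $Q=\sum_jQ_j$ as short as possible. If $\alpha(Q)\ge2$ for some root, then by Eq.~(\ref{minuscule}) one of them has $\alpha(Q_j)=1$. By Eq.~(\ref{shorten}), replacing it by $Q_j-\alpha^\vee$ preserves its length and shortens $Q$, which is a contradiction. Hence $Q$ satisfies Eq.~(\ref{minuscule}), and it is a shortest weight in $q$. Because no two of the charges attract,
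\begin{equation}
N(q)=\sum_j|Q_j|^2+2\sum_{i<j}\langle Q_i,Q_j\rangle\ge\sum_jN(q_j).
\end{equation}
If $q$ is irreducible, this is possible only for $k=1$. Then $q=q_1$, so $q$ is stable.

\subsection{The Smallest Charge}

What is left of part (d) is algebra. A non-zero charge that is not irreducible is a sum of charges with strictly smaller $N$. Since only finitely many charges lie below any given value of $N$, induction shows that the irreducible charges generate $\pi_2(M)$.

Moreover, \emph{a non-zero charge that is not irreducible has a splitting in which no two charges attract}. To see this, choose a splitting with the smallest value of $\sum_jN(q_j)$, which is at most $N(q)$. Merging an attracting pair would strictly lower this sum. The result would be either a better splitting or the inequality $N(q)<N(q)$, and both are impossible.

Suppose now that $\pi_2(M)\cong\Z$. The orthogonal projection of $\mathfrak t$ onto the centre of the Lie algebra of $H_0$ annihilates the coroots, and so it defines a homomorphism on charges. Its kernel is finite, because the coroots span the orthogonal complement of the centre. It therefore has the form $q\mapsto q\zeta$ with $\zeta\ne0$. Averaging over the Weyl group performs the same projection, so
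\begin{equation}
\avg_w\,\langle Q,wQ'\rangle=qq'|\zeta|^2\qquad\text{for }Q\in q,\ Q'\in q'. \label{weyl}
\end{equation}
This shows that charges of opposite sign always attract, whatever non-Abelian flux they carry. Every splitting of $\pm1$ contains charges of both signs, and hence $\pm1$ are irreducible. This completes the proof of the theorem.

\section{Monopoles in Specific Theories}

In all of the following examples, the potential is any function that satisfies (V1) and (V2) and gives the stated breaking.

For ${\rm SU}(2)\to{\rm U}(1)$, the theorem shows that the energy attains its minimum in the charge-one sector for every positive Higgs coupling.

For ${\rm SU}(5)\to[{\rm SU}(3)\times{\rm U}(1)_{\rm em}]/\Z_3$, we can include both the GUT and the electroweak Higgs fields, with any hierarchy between their scales. The unit charge has the weight
\begin{equation}
Q=i\,{\rm diag}(0,0,-1,1,0)=i\,{\rm diag}\left(-\tfrac13,-\tfrac13,-\tfrac13,1,0\right)+i\,{\rm diag}\left(\tfrac13,\tfrac13,-\tfrac23,0,0\right).
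\end{equation}
The first term is the generator of electric charge and the second is a colour generator. There is therefore a stable monopole with exactly Dirac's charge $g=2\pi/e$, accompanied by a colour magnetic field. The same holds for any larger group broken to this subgroup, however many intermediate stages there are and however light the multiply charged monopoles may be.

For ${\rm SU}(n)\to{\rm U}(1)^{n-1}$, the charges form the coroot lattice. Its shortest non-zero vectors are irreducible, so all $n(n-1)$ coroots are charges of stable monopoles. With an adjoint Higgs field and no potential, only the $n-1$ simple coroots and their negatives are fundamental, and the others are at the threshold for fission~\cite{Weinberg}.

If $H_0$ is simple, the Weyl average of $\langle Q,wQ'\rangle$ vanishes. For non-zero weights its terms do not all vanish, because the Weyl group acts irreducibly on $\mathfrak t$. Hence any two non-zero charges attract, and every non-zero charge is irreducible. In these theories, which include those with $\Z_2$ and $\Z_n$ monopoles, every charged sector contains a stable monopole.

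The test in part (d) is only a sufficient condition. For ${\rm SU}(5)\to[{\rm SU}(3)\times{\rm SU}(2)\times{\rm U}(1)]/\Z_6$, the unit charge passes it, but $N(2)=2N(1)$. The Coulomb force between two unit monopoles can then vanish, and Gardner and Harvey argued that the Higgs masses decide whether they bind~\cite{GH}. The theorem does not settle such borderline cases.

\section{Conclusions}

The topological argument for magnetic monopoles can be strengthened to a statement about particles. In a grand unified theory with massive physical scalars, every charge is a sum of charges of smooth, absolutely stable monopoles. Each of them has a Coulomb field with the shortest weight that its charge allows, and when the charge is an integer the smallest value is always among them. The inverse-square law, which is usually assumed in classifying monopoles, follows here from the field equations.

These results are classical, and stability has been meant in the energetic sense. I have not treated quantum corrections, time evolution or massless scalars, nor shown that the minimisers are unique or spherically symmetric. In particular, it remains to be shown that the SU(2) minimiser is the hedgehog of 't~Hooft and Polyakov for every value of the Higgs coupling.

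\end{document}
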